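\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathbf p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Self-similar solutions for the Ericksen-Leslie system]{Backward self-similar solutions for the 3-D simplified Ericksen-Leslie system with arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three dimensional simplified Ericksen-Leslie system has infinitely many smooth backward self-similar solutions, for every viscosity and every elastic coupling constant. The velocity and the gradient of the director both blow up at the self-similar rate. Hence the Liouville theorem of Ne\v cas-R\r u\v zi\v cka-\v Sver\'ak and Tsai fails for nematic liquid crystal flow, whatever the physical constants are.
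\end{abstract}

\maketitle

\section{Introduction}

\subsection{The simplified Ericksen-Leslie system}

The following model of nematic liquid crystal flow was proposed by Lin \cite{Lin}; see also Lin-Liu \cite{LL}:
\begin{equation}\label{EL}
\left\{\begin{array}{l}
v_t+v\cdot\nabla v-\nu\Delta v+\nabla p=-\Lambda\nabla\cdot(\nabla n\odot\nabla n),\\
\nabla\cdot v=0,\\
n_t+v\cdot\nabla n=\Delta n+|\nabla n|^2n.
\end{array}\right.
\end{equation}
Here $v\in\R^3$ is the velocity, $n\in\BS^2$ is the director, and $(\nabla n\odot\nabla n)_{\alpha\beta}=\partial_\alpha n\cdot\partial_\beta n$. The viscosity $\nu$ and the coupling constant $\Lambda$ are positive. The relaxation constant of the director has been set to one by a change of the time unit.

A solution in $\R^3\times(-\infty,0)$ is called backward self-similar if
\begin{equation}\label{ss}
v(x,t)=\frac1{\sqrt{-t}}V\Big(\frac x{\sqrt{-t}}\Big),\qquad n(x,t)=u\Big(\frac x{\sqrt{-t}}\Big).
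\end{equation}
We denote
$$
b=\frac x2+V,\qquad S=\nabla u\odot\nabla u,\qquad T=S-\frac12|\nabla u|^2I.
$$
Then the profile $(V,u)$ has to satisfy $\nabla\cdot V=0$ and
\begin{gather}
-\nu\Delta V+\tfrac12(V+x\cdot\nabla V)+V\cdot\nabla V+\nabla P=-\Lambda\nabla\cdot T,\label{V}\\
\Delta u+|\nabla u|^2u=b\cdot\nabla u.\label{u}
\end{gather}
Note that (\ref{u}) implies $\nabla\cdot T=Sb$.

\subsection{Main results}

For constant $n$, the ansatz (\ref{ss}) is Leray's \cite{Le}. Ne\v cas-R\r u\v zi\v cka-\v Sver\'ak \cite{NRS} and Tsai \cite{Ts} proved that in this case $V=0$ as soon as $V\in L^q(\R^3)$ for some $3\le q<\infty$. For the harmonic map heat flow alone, self-similar profiles are the quasi-harmonic spheres of Lin-Wang \cite{LW99}. Corotational examples from $\R^d$ to $\BS^d$ were found by Fan \cite{Fan}, and further examples by Gastel \cite{Ga}. The corotational ansatz is not available for maps from $\R^3$ to $\BS^2$.

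For (\ref{EL}), global weak solutions are known in two dimensions \cite{LLW,Ho}, and in three dimensions for directors in a hemisphere \cite{LW16}. Huang-Lin-Liu-Wang \cite{HLLW} gave examples of finite time singularities in bounded three dimensional domains. Lai-Lin-Wang-Wei-Zhou \cite{LLWWZ} constructed type II singularities in two dimensions for a small coupling constant. We know of no result in the literature which decides whether (\ref{EL}) has self-similar singularities. Our first theorem answers this question for all values of the constants, in particular for $\nu=\Lambda=1$.

\begin{theorem}\label{thm1}
Let $\nu>0$ and $\Lambda>0$ be arbitrary. For every sufficiently large integer $k$, the system (\ref{EL}) has a smooth solution of the form (\ref{ss}) whose profile $(V_k,u_k)$ satisfies
$$
V_k\not\equiv0,\qquad \nabla u_k\not\equiv0,\qquad |V_k(x)|+|\nabla u_k(x)|\le\frac{C_k}{1+|x|}.
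$$
The field $V_k$ is axisymmetric, and $u_k(\mathsf R_\theta x)=\mathsf R_{k\theta}u_k(x)$, where $\mathsf R_\theta$ is the rotation by the angle $\theta$ about the third axis.
\end{theorem}

Thus $\|v(t)\|_{L^\infty}$ and $\|\nabla n(t)\|_{L^\infty}$ are both positive multiples of $(-t)^{-1/2}$, and the origin is the only singular point at $t=0$. The second theorem describes the profiles. It shows that infinitely many of them are distinct modulo the symmetries of (\ref{EL}). We use cylindrical coordinates $(r,\theta,z)$.

\begin{theorem}\label{thm2}
There are radii $R_k=(1+o(1))(7\Lambda\nu^{-1}\log k)^{1/2}$ such that, as $k\to\infty$,
$$
\|\nabla u_k\|_{L^\infty}=k^{3/2+o(1)},\qquad \|V_k\|_{L^\infty}\ge\Big(\frac12-o(1)\Big)R_k .
$$
Moreover, in the variable $\zeta=r-R_k+iz$, the measures $|\nabla u_k|^2\,dr\,dz$ on $\{|\zeta|\le1\}$ converge to $24\pi$ times the Dirac mass at $0$.
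\end{theorem}

The director consists of three thin coaxial rings. The cross-section of each ring is a harmonic sphere, and the orientations alternate. Neighboring rings attract each other and tend to swell. The twist $k$ acts as a mass term and stops the swelling.

The fluid is not a perturbation in this construction. The mobility of a thin ring grows like the logarithm of its inverse thickness, so the rings drag the fluid along at nearly their own speed. This moves the radius from the value $\sqrt2$ of the shrinking circle to $R_k$. It also nearly cancels the drift $x/2$, which would otherwise pull the rings apart. The main point is to find another force which balances the attraction. We use the \emph{differences} between the viscous drags on the three rings. They are smaller than the drags by one logarithm, and they are computed in Proposition \ref{drag}. Two equal rings in line would feel the same drag to this order, which is why we take three.

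The director equation is treated by the finite dimensional reduction that goes back to Floer-Weinstein \cite{FW} and Bahri-Coron \cite{BC}. The interaction of bubbles of opposite orientation was studied by Topping \cite{To}. A ring of bubbles was used by D\'avila-del Pino-Pesce-Wei \cite{DPPW} to construct type II singularities of the harmonic map flow.

\begin{remark}
Our solutions satisfy $\int_{B_r}(|v|^2+|\nabla n|^2)\,dx\le C_kr$ for all $r>0$ and $t<0$. We do not claim that their total energy is finite, or that they are stable.
\end{remark}

The paper is organized as follows. In Section 2 we fix the parameters and build an approximate director. In Section 3 we solve (\ref{u}) for a given velocity, up to six Lagrange multipliers, and we derive the conditions under which they vanish. In Section 4 we compute the velocity and the drags, and we prove the theorems.

\section{The reduced system and the approximate director}

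\subsection{The reduced system}

For $\pp=(\varsigma,\alpha_1,\alpha_3,\ell_1,\ell_2,\ell_3)\in(0,\infty)^6$, let $(\xi_1,\xi_2,\xi_3)=(-\alpha_1,0,\alpha_3)$. We write $i\sim j$ if $|i-j|=1$. A bar over an indexed quantity denotes its mean over $j=1,2,3$. Set
$$
A_j=\sum_{i\sim j}\frac{\ell_i\ell_j}{(\xi_j-\xi_i)^3},\qquad d_j=-\log\ell_j-\sum_{i\ne j}\log|\xi_i-\xi_j| .
$$
Note that $\bar A=0$. We define $\cR_\infty(\pp)\in\R^6$ by
\begin{equation}\label{Rinf}
\cR_\infty=\Big(1-\varsigma^2,\ \big(A_j+\varsigma^2(d_j-\bar d)\big)_{j=1,3},\ \Big(\ell_j-\sum_{i\sim j}\frac{\ell_i}{(\xi_i-\xi_j)^2}\Big)_{j=1,2,3}\Big).
\end{equation}

\begin{lemma}\label{alg}
The map $\cR_\infty$ has a zero $\pp_*$ with $\varsigma=1$ at which its derivative is invertible.
\end{lemma}

\begin{proof}
We eliminate the unknowns one by one, each time by an equation whose derivative in that unknown does not vanish. First $\varsigma=1$, $\ell_1=\ell_2\alpha_1^{-2}$ and $\ell_3=\ell_2\alpha_3^{-2}$. Write $x=\alpha_1$, $y=\alpha_3$. The remaining equations are
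$$
x^{-4}+y^{-4}=1,\qquad 3\ell_2^2=x^5\mathsf a,\qquad 3\ell_2^2=y^5\mathsf b,
$$
where $\mathsf a=\log\frac{x^3}{x+y}$ and $\mathsf b=\log\frac{x+y}{y^3}$.

We take $x\ge2^{1/4}$. The first equation gives $y=y(x)\in(1,2^{1/4}]$, with $y'=-\vartheta$ and $\vartheta=(y/x)^5\le1$. Since $\mathsf b\ge\log\sqrt2>1/3$, the third equation determines $\ell_2>0$. It remains to find a simple zero of $\mathsf g(x)=x^5\mathsf a-y^5\mathsf b$.

We have $\mathsf g(2^{1/4})<0$ and $\mathsf g(x)\to+\infty$ as $x\to\infty$, so a zero exists. At this zero $\mathsf a>0$. Since $\mathsf a'\ge2/x$ and $\mathsf b'\le(1+5\vartheta)/(2y)$, we get there
$$
\mathsf g'\ge2x^4+y^4\Big(\frac{5\vartheta}3-\frac{1+5\vartheta}2\Big)\ge2x^4-\frac43y^4>0 .\qedhere
$$
\end{proof}

We fix a small closed ball $\mathcal P$ centered at $\pp_*$, which is mapped by $\pp\mapsto\pp-\cR_\infty'(\pp_*)^{-1}\cR_\infty(\pp)$ into the concentric ball of half the radius, and in which $\pp_*$ is the only zero of $\cR_\infty$.

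\subsection{Parameters and notations}

For large $k$, define the small number $\eps$ by
$$
32k^2\eps^4L^3=1,\qquad L=\log(1/\eps),
$$
and let $R_0=(14\Lambda L/\nu)^{1/2}$. For $\pp\in\mathcal P$ we set
$$
R=\varsigma R_0,\quad \kappa=\frac kR,\quad \delta=8RL\eps^2,\quad \lambda=\eps\delta,\quad a_j=\delta\xi_j,\quad \lambda_j=\lambda\ell_j .
$$
Then
\begin{equation}\label{scales}
\kappa^2\delta^2=\frac2L,\qquad \frac{8\eps^2}\delta=\frac1{RL}.
\end{equation}
Throughout the paper, $C$ and $c$ are positive constants depending only on $\nu$ and $\Lambda$. The notation $A\lesssim B$ means $A\le CL^CB$. The symbol $o(1)$ refers to $k\to\infty$ and is uniform in all other parameters.

Let $\Sigma=\mathrm{diag}(1,-1,1)$. A map $\phi:\R^3\to\R^3$ with values in the director space is called \emph{equivariant} if
$$
\phi(\mathsf R_\theta x)=\mathsf R_{k\theta}\phi(x),\qquad \phi(x_1,-x_2,-x_3)=\Sigma\phi(x).
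$$
A vector or tensor field on $\R^3$ is called \emph{symmetric} if it is invariant under these isometries of the domain. Such objects are determined by their restriction to the half plane $\theta=0$, where we use the coordinate $\zeta=r-R+iz$. We write $D$ for the gradient in $\zeta$, $d\zeta$ for the area element, $b^\parallel=(b^r,b^z)$ for the meridional part of a vector, and $\phi'=(\phi_1,\phi_2,0)$. For equivariant $\phi$,
$$
|\nabla\phi|^2=|D\phi|^2+\frac{k^2}{r^2}|\phi'|^2,\qquad \Delta\phi=\Delta_\zeta\phi+\frac1r\partial_r\phi-\frac{k^2}{r^2}\phi'.
$$

Let $\chi$ be a smooth radial cut-off function in the plane, with $\chi=1$ on the disc of radius $1/2$ and $\chi=0$ outside the unit disc. Fix $c_0\in(0,1)$ with $3c_0<\min\{\alpha_1,\alpha_3\}$ on $\mathcal P$, and set
\begin{gather*}
\Omega_j=\{|\zeta-a_j|<c_0\delta\},\qquad \Omega=\textstyle\bigcup_j\Omega_j,\qquad y_j=(\zeta-a_j)/\lambda_j,\\
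s=\min_j|\zeta-a_j|,\qquad \varrho=\lambda+s,\qquad \rho=\min\{\varrho,\delta\}\max\Big\{1,\frac{|x|}{2R}\Big\}.
\end{gather*}

\subsection{The approximate director}

Let $\Pi(w)=(2w,1-|w|^2)/(1+|w|^2)\in\BS^2$ be the inverse stereographic projection, and let $\omega(y)=\Pi(1/y)$. Our three bubbles are
$$
\omega_1=\Pi(1/y_1),\qquad\omega_2=\Pi(-1/\bar y_2),\qquad\omega_3=\Pi(1/y_3).
$$
Let $\Psi(\zeta)=\kappa K_1(\kappa|\zeta|)\bar\zeta/|\zeta|$, where $K_1$ is the modified Bessel function. Then $\Delta_\zeta\Psi=\kappa^2\Psi$ for $\zeta\neq0$, and
\begin{gather}
|\Psi|+|\zeta||D\Psi|\le C|\zeta|^{-1}e^{-\kappa|\zeta|/2},\label{bes1}\\
|\Psi-\zeta^{-1}|+|\zeta||D(\Psi-\zeta^{-1})|\le C\kappa^2|\zeta|\big(1+|\log\kappa|\zeta||\big)\quad\text{for }\kappa|\zeta|\le1.\label{bes2}
\end{gather}
We define $U$ as the equivariant map which equals $\Pi(w)$ on $\theta=0$, where
$$
w=\chi(\zeta)\big[\lambda_1\Psi(\zeta-a_1)-\lambda_2\overline{\Psi(\zeta-a_2)}+\lambda_3\Psi(\zeta-a_3)\big].
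$$
Thus $U=e_3=(0,0,1)$ for $|\zeta|\ge1$. Since $tK_1(t)=1+t^2(f_1(t^2)+f_2(t^2)\log t)$ with entire $f_1,f_2$, the function $1/w$ is $C^2$ near each $a_j$. Hence $U\in C^2(\R^3;\BS^2)$. We also set
$$
w_0=\frac{\lambda_1}{\zeta-a_1}-\frac{\lambda_2}{\bar\zeta-a_2}+\frac{\lambda_3}{\zeta-a_3}.
$$
By (\ref{bes2}) and (\ref{scales}),
\begin{equation}\label{w0}
|w|\le C\eps,\qquad Dw=Dw_0+o(\eps/\delta)\qquad\text{on }\partial\Omega_j .
\end{equation}

\begin{lemma}\label{approx}
It holds that
\begin{gather}
|U'|+\varrho|\nabla U|\le C\lambda\varrho^{-1}e^{-\kappa s/3},\label{U1}\\
|U-\omega_j|+\varrho|D(U-\omega_j)|\le C\eps\quad\text{in }\Omega_j,\label{U2}\\
\big|\Delta U+|\nabla U|^2U\big|\lesssim\eps^2\varrho^{-2}e^{-\kappa s/3}.\label{U3}
\end{gather}
\end{lemma}

\begin{proof}
By (\ref{bes1}), $|w|+s|Dw|\le C\lambda s^{-1}e^{-\kappa s/2}$. In $\Omega_j$, let $g$ be the difference between $w$ and the $j$-th term of $w_0$. Then (\ref{bes1}) and (\ref{bes2}) give
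\begin{equation}\label{g}
|g|+s|Dg|\le C\eps,\qquad |Dg|\le C\frac\eps\delta(1+|\log\kappa s|).
\end{equation}
Hence $1+|w|$ is comparable to $\varrho/s$ everywhere. Since $|d^m\Pi(w)|\le C(1+|w|)^{-1-m}$ for $m=1,2$, we obtain (\ref{U1}) and (\ref{U2}).

On $\theta=0$ we have $\Delta U+|\nabla U|^2U=d\Pi_w(\mathcal T)$, with
$$
\mathcal T=\Delta_\zeta w+\frac1r\partial_rw-\frac{k^2}{r^2}\,\frac{1-|w|^2}{1+|w|^2}\,w-\frac{8\bar w\,\partial w\,\bar\partial w}{1+|w|^2}.
$$
For $|\zeta|\ge1/2$ all terms are $O(\kappa^2e^{-\kappa s/2})$, which suffices. For $|\zeta|\le1/2$ we use $\Delta_\zeta w=\kappa^2w$, and bound $|d\Pi_w(\mathcal T)|$ by a constant times
$$
|DU|+\kappa^2|\zeta||U'|+\frac{\kappa^2|w|^3}{(1+|w|^2)^2}+\frac{|w||\partial w||\bar\partial w|}{(1+|w|^2)^2}.
$$
The first two terms are at most $C\lambda\varrho^{-2}e^{-\kappa s/3}$, and $\lambda\le\eps^2$. The third is at most $C\kappa^2\lambda^2\varrho^{-2}e^{-\kappa s/2}$, and $\kappa\lambda\le\eps$. Outside $\Omega$, the fourth is at most $C\lambda^3s^{-5}e^{-\kappa s/2}\le C\eps^3\varrho^{-2}e^{-\kappa s/2}$.

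In $\Omega_j$, one of the factors $\partial w$, $\bar\partial w$ is a derivative of $g$ alone. By (\ref{g}), the fourth term is then at most
$$
C\frac{\lambda^2s|Dg|}{\varrho^4}\lesssim\frac{\lambda^2\eps}{\delta\varrho^3}\le\frac{\eps^2}{\varrho^2}.\qedhere
$$
\end{proof}

\section{Solvability and balancing conditions for the director}

Let $\cA=\Delta-\frac x2\cdot\nabla$. It is symmetric with respect to the measure $dm=(2\pi R)^{-1}e^{(R^2-|x|^2)/4}dx$. On axisymmetric functions, $dm$ has a density with respect to $d\zeta$ which is $1+O(R|\zeta|)$ for $|\zeta|\le1/R$, and at most $Ce^{R|\zeta|}$ for $|\zeta|\le1$.

We call $\phi$ \emph{tangent} if $\phi\cdot U=0$, and we denote by $\mathsf P_U$ the projection onto $U^\perp$. Set
\begin{gather*}
\cL\phi=\mathsf P_U\cA\phi+|\nabla U|^2\phi,\\
Q(\phi)=\int\big(|\nabla\phi|^2-|\nabla U|^2|\phi|^2\big)dm,\qquad H(\phi)=\int\big(|\nabla\phi|^2+\rho^{-2}|\phi|^2\big)dm .
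\end{gather*}
For $j=1,2,3$ and $i=1,2$, we define equivariant tangent fields by
$$
Z_{ji}=\lambda_j^{-2}\chi(y_j)\,\mathsf P_U\Xi_{ji},\qquad \Xi_{j1}=\lambda_j\partial_r\omega_j,\qquad \Xi_{j2}=(\zeta-a_j)\cdot D\omega_j .
$$
Let $\mathcal H$ be the Hilbert space of equivariant tangent fields with $H(\phi)<\infty$ and $\int\phi\cdot Z_{ji}\,dm=0$ for all $j,i$.

\subsection{Coercivity}

We begin with one bubble in the plane. The form $\int_{\R^2}(|D\psi|^2-|D\omega|^2|\psi|^2)dy$, on fields $\psi\perp\omega$, is the second variation of the identity map of $\BS^2$. It is nonnegative. Its kernel consists of the fields $d\Pi_{1/y}(c_1+c_2/y+c_3/y^2)$ with $c_i\in\mathbb C$, and it is coercive modulo the kernel in the norm
$$
\|\psi\|^2=\int_{\R^2}\big(|D\psi|^2+(1+|y|^2)^{-2}|\psi|^2\big)dy ;
$$
see Smith \cite{Sm}. Let $\Xi_1=\partial_{y_1}\omega$, $\Xi_2=y\cdot D\omega$ and $l_i(\psi)=\int\chi(y)\,\psi\cdot\Xi_i\,dy$.

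\begin{lemma}\label{model}
Let $N$ be large. Let $\psi\in H^1(B_{N^2})$ satisfy $\psi\perp\omega$ and $\psi(\bar y)=\Sigma\psi(y)$, and set
$$
Q_0=\int_{B_{N^2}}\big(|D\psi|^2-|D\omega|^2|\psi|^2\big),\qquad H_0=\int_{B_{N^2}}\Big(|D\psi|^2+\frac{|\psi|^2}{1+|y|^2}\Big).
$$
There is an absolute constant $C_0$ such that $J=Q_0+C_0(N^{-1}H_0+l_1^2+l_2^2)$ is nonnegative, and
$$
H_0\le C(\log N)^2\Big(J+N^{-2}\int_{\partial B_{N^2}}|\psi|^2\Big).
$$
\end{lemma}

\begin{proof}
The symmetric elements of the kernel are those with real $c_i$. They are spanned by $\Xi_1$, $\Xi_2$ and a field $\Xi_0$ with $l_1(\Xi_0)=l_2(\Xi_0)=0$, $|\Xi_0|\to2$ at infinity and $|D\Xi_0|\le C(1+|y|)^{-2}$.

Let $\hat\psi$ be equal to $\psi$ in $B_N$, and bounded and harmonic outside. Let $\mathsf A=B_{N^2}\setminus B_N$. Consider the $m$-th Fourier mode of $\psi$ on $\partial B_N$. Its least Dirichlet energy in $\mathsf A$, with free data on the outer circle, is $\tanh(|m|\log N)$ times its energy in $\{|y|>N\}$. Therefore
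$$
\int_{|y|>N}|D\hat\psi|^2\le(1+CN^{-2})\int_{\mathsf A}|D\psi|^2 .
$$
The mean of $|\hat\psi|^2$ on each circle of radius at least $N$ is at most $CH_0$. Hence $\tilde\psi=\hat\psi-(\hat\psi\cdot\omega)\omega$ satisfies
$$
0\le\int_{\R^2}\big(|D\tilde\psi|^2-|D\omega|^2|\tilde\psi|^2\big)\le Q_0+CN^{-1}H_0 .
$$
For large $C_0$ this gives $N^{-1}H_0\le J$. By coercivity, there is $t\in\R$ with
$$
\|\tilde\psi-t\Xi_0\|^2\le CJ,\qquad t^2\le CH_0 .
$$
Since the form is nonnegative on $\tilde\psi$, and $\tilde\psi=\psi$ in $B_N$, we also have
$$
\int_{\mathsf A}|D\psi|^2\le Q_0+CN^{-2}H_0+\int_{|y|>N}|D\tilde\psi|^2\le CJ .
$$
So $e=\psi-t\Xi_0$ satisfies $\int_{B_{N^2}}|De|^2+\int_{B_1}|e|^2\le CJ$. Integrating along rays, the mean of $|e|^2$ on each circle of radius between $1$ and $N^2$ is at most $CJ\log N$. On the outer circle this gives
$$
t^2\le CJ\log N+CN^{-2}\int_{\partial B_{N^2}}|\psi|^2 .
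$$
The lemma follows by writing $\psi=e+t\Xi_0$ in $H_0$.
\end{proof}

\begin{lemma}\label{coer}
For large $k$ and all $\phi\in\mathcal H$, it holds that $H(\phi)\le CL^3Q(\phi)$.
\end{lemma}

\begin{proof}
A tangent field satisfies $|\phi_3|\le|U'||\phi|$. Outside $\Omega$ we have $|U'|+\rho|\nabla U|\le C\eps$ by (\ref{U1}). Using (\ref{scales}) and $r\le|x|$, we get
\begin{equation}\label{mass}
\frac{k^2}{r^2}|\phi'|^2-|\nabla U|^2|\phi|^2\ge\frac{k^2}{2r^2}|\phi|^2,\qquad \frac{k^2}{r^2}\ge\frac c{L\rho^2}\qquad\text{outside }\Omega .
\end{equation}
Thus the part of $Q$ outside $\Omega$ is at least $cL^{-1}H_{\rm out}$, where $H_{\rm out}$ is the corresponding part of $H$.

In $\Omega_j$, $\rho$ is comparable to $\varrho$, and $\kappa|U'|\le C\eps/\varrho$. Let $\psi=\phi-(\phi\cdot\omega_j)\omega_j$. By (\ref{U2}),
$$
|\psi-\phi|+\varrho|D(\psi-\phi)|\le C\eps(|\phi|+\varrho|D\phi|).
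$$
Each $\omega_j$ is the image of $\omega(y_j)$ under an isometry of $\BS^2$ that commutes with $\Sigma$. So we may apply Lemma \ref{model} in the variable $y_j$, with $N^2=c_0\delta/\lambda_j$. The orthogonality conditions give $l_i^2\le C\eps^2H(\phi)$. With $J_j\ge0$ the resulting quantities, we obtain
$$
Q(\phi)\ge\sum_jJ_j+\frac cLH_{\rm out}-C\eps^{1/2}H(\phi).
$$
By the trace inequality, the mean of $|\phi|^2$ on $\partial\Omega_j$ is at most $CH_{\rm out}$. Hence Lemma \ref{model} gives $H(\phi)\le CL^2(\sum_jJ_j+H_{\rm out})$, and the lemma follows.
\end{proof}

\subsection{Solvability}

We introduce the weight $\eta=\eps+\chi(\zeta)e^{-\kappa|\zeta|/4}$ and the norms
$$
\|\phi\|_*=\sup\frac{|\phi|+\rho|\nabla\phi|}\eta+H(\phi)^{1/2},\qquad \|h\|_{**}=\sup\frac{\rho^2|h|}\eta+\|\rho h\|_{L^2(m)} .
$$

\begin{lemma}\label{lin}
Let $h$ be equivariant and tangent, with $\|h\|_{**}<\infty$. There are unique $\phi\in\mathcal H$ and $c_{ji}\in\R$ such that $\cL\phi=h+\sum c_{ji}Z_{ji}$. Moreover, $\phi\in W^{2,q}_{loc}$ for all $q<\infty$, and $\|\phi\|_*+\sum|c_{ji}|\lesssim\|h\|_{**}$.
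\end{lemma}

\begin{proof}
We may assume $\|h\|_{**}=1$.

{\bf Step 1.} Energy estimate. Lemma \ref{coer} and the Lax-Milgram theorem give a unique weak solution, with $H(\phi)\lesssim1$. By averaging over the symmetry group, the equation holds against all tangent test fields. Testing with $\lambda_j^2Z_{ji}$ gives $|c_{ji}|\lesssim1$. Since $\phi\cdot U=0$,
\begin{equation}\label{sys}
\cA\phi+|\nabla U|^2\phi+\big(2\nabla U\cdot\nabla\phi+\mathsf P_U\cA U\cdot\phi\big)U=h+\sum c_{ji}Z_{ji},
\end{equation}
so $\phi\in W^{2,q}_{loc}$. For $|x|\le10R$, rescale the ball $B=B_{c\rho(x)}(x)$ to unit size. By Lemma \ref{approx}, the coefficients of (\ref{sys}) are then bounded, and $\rho$, $\eta$ vary by bounded factors. The interior estimates give
\begin{equation}\label{loc}
|\phi(x)|+\rho|\nabla\phi(x)|\lesssim\Big(\frac1{|B|}\int_B|\phi|^2\Big)^{1/2}+\eta(x).
\end{equation}
For $|\zeta|\le1/\kappa$, the mean of $|\phi|^2$ over $B$ is at most $CH(\phi)$ by axial symmetry. So $|\phi|\lesssim1$ there.

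{\bf Step 2.} Maximum principle. Where $|\zeta|>1/\kappa$ and $\phi\ne0$, (\ref{sys}) and (\ref{mass}) give
$$
-\cA|\phi|+\frac{k^2}{2r^2}|\phi|\le|h|\le CL\frac{k^2}{r^2}\eta .
$$
Note that $\phi=0$ on the axis. A direct computation gives $\cA\eta\le\frac{k^2}{4r^2}\eta$ for $|\zeta|>1/\kappa$. Here the terms with derivatives of $\chi$ are exponentially small, and are absorbed by the constant $\eps$.

Choose $M\lesssim1$ so large that $e=|\phi|-M\eta$ is nonpositive on $|\zeta|=1/\kappa$, and satisfies $-\cA e+\frac{k^2}{2r^2}e\le0$ where $|\zeta|>1/\kappa$ and $e>0$. Testing with $e_+\in H^1(m)$ gives $e_+=0$. Thus $|\phi|\lesssim\eta$ everywhere. By (\ref{loc}), also $\rho|\nabla\phi|\lesssim\eta$ for $|x|\le10R$.

{\bf Step 3.} The gradient at infinity. Let $|x|\ge10R$ and $\tilde\phi(y,t)=\phi(y/\sqrt{-t})$. Consider the cylinder $|y-x|\le\rho(x)$, $0\le-1-t\le\rho(x)^2$. There $|y|/\sqrt{-t}\ge2R$. In the region $|\cdot|\ge2R$ we have $U=e_3$ and $\eta=\eps$, and $\rho$ is homogeneous of degree one. So on this cylinder
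$$
|\partial_t\tilde\phi-\Delta\tilde\phi|=|t|^{-1}|h(y/\sqrt{-t})|\le C\eps\rho(x)^{-2},\qquad|\tilde\phi|\lesssim\eps .
$$
The interior estimate for the heat equation gives $\rho|\nabla\phi(x)|\lesssim\eps$.
\end{proof}

Let $\mathcal V$ be the set of continuous symmetric vector fields $V$ such that, for all $x$,
\begin{equation}\label{VV}
(R_0+|x|)|V(x)|\le L^2,\qquad (R_0+|x|)\|V\|_{L^8(B_1(x))}\le L^{1/8}.
\end{equation}
It is convex, and closed in the topology of locally uniform convergence.

\begin{proposition}\label{dir}
Let $k$ be large, $\pp\in\mathcal P$ and $V\in\mathcal V$. There is a unique $\phi\in\mathcal H$ with $\|\phi\|_*\le\eps^{3/2}$ such that $u=\sqrt{1-|\phi|^2}\,U+\phi$ satisfies
\begin{equation}\label{proj}
\mathsf P_U\big(\Delta u+|\nabla u|^2u-b\cdot\nabla u\big)=\sum c_{ji}Z_{ji}
\end{equation}
for some $c_{ji}\in\R$. Moreover $\|\phi\|_*\lesssim\eps^2$, and $(\pp,V)\mapsto u$ is continuous with values in $C^1_{loc}$.
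\end{proposition}

\begin{proof}
Let $\gamma=\sqrt{1-|\phi|^2}$. The left side of (\ref{proj}) equals $E_0+\cL\phi+\mathcal N(\phi)$, where
\begin{align*}
E_0&=\Delta U+|\nabla U|^2U-b\cdot\nabla U,\\
\mathcal N(\phi)&=(\gamma-1)E_0+2\nabla\gamma\cdot\nabla U+(|\nabla u|^2-|\nabla U|^2)\phi-\mathsf P_U(V\cdot\nabla\phi).
\end{align*}
On the support of $\nabla U$ we have $|b|\lesssim1$. So Lemma \ref{approx} gives $|E_0|\lesssim\eps^2\varrho^{-2}e^{-\kappa s/3}$, and $\|E_0\|_{**}\lesssim\eps^2$.

Next, $\rho|\nabla U|\le C$ and $\rho|V|\lesssim\delta$. Hence on the ball $\|\phi\|_*\le\eps^{3/2}$ we have, pointwise,
$$
\rho^2|\mathcal N(\phi_1)-\mathcal N(\phi_2)|\lesssim\eps^{3/2}\big(|\phi_1-\phi_2|+\rho|\nabla(\phi_1-\phi_2)|\big).
$$
This gives $\|\mathcal N(\phi_1)-\mathcal N(\phi_2)\|_{**}\lesssim\eps^{3/2}\|\phi_1-\phi_2\|_*$. Since $\mathcal N(0)=0$, Lemma \ref{lin} and the contraction principle give existence, uniqueness and the estimate.

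For fixed $k$, the solutions are bounded in $W^{2,q}_{loc}$. Along a convergent sequence of data, every $C^1_{loc}$ limit of solutions solves the limiting problem with the same bound. So continuity follows from uniqueness.
\end{proof}

We record some consequences. By Lemma \ref{approx} and $|u-U|+\rho|\nabla(u-U)|\lesssim\eps^2\eta$, in $\Omega_j$ we have
\begin{equation}\label{in}
|u-\omega_j|+\varrho|D(u-\omega_j)|\le C\eps,\qquad |u'|+\varrho|\nabla u|\le C\lambda/\varrho .
\end{equation}
Outside $\Omega$, the same bounds give
\begin{equation}\label{out}
\int_{\{|\zeta|\le1\}\setminus\Omega}|\nabla u|^2d\zeta\lesssim\eps^2,\qquad |\nabla u|\lesssim\frac\eps{R+|x|}\quad\text{for }|\zeta|\ge\tfrac12 .
\end{equation}
Recall that $D\omega\odot D\omega=4(1+|y|^2)^{-2}I$. We define
$$
q(y)=\frac4{(1+|y|^2)^2}\mathbf 1_{\{|y|\le\eps^{-1/2}\}},\qquad q_j=\lambda_j^{-2}q(y_j),
$$
and we call the support of $q_j$ the $j$-th \emph{core}. By (\ref{in}), and since $\kappa|u'|\le C\eps/\varrho$, the matrix $S$ differs in $\Omega_j$ from $D\omega_j\odot D\omega_j$ by at most $C\eps\lambda\varrho^{-3}$. Therefore
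\begin{equation}\label{Sb}
\int_{\Omega_j}|Sb-q_jb^\parallel|\,d\zeta\lesssim\eps,\qquad\int_{\Omega_j}|Du|^2d\zeta=8\pi+O(\eps).
\end{equation}

\subsection{Balancing conditions}

Let $W=r/R$. We regard the holomorphic functions $X=1$ and $X=\zeta-a_j$ as planar vector fields, and we define
$$
I_j(X)=\int_{\Omega_j}W\,\big(\Delta u+|\nabla u|^2u-b\cdot\nabla u\big)\cdot(X\cdot Du)\,d\zeta .
$$

\begin{proposition}\label{poh}
For the map $u$ of Proposition \ref{dir}, it holds that
\begin{align}
I_j(1)&=\frac{4\pi}R+\frac{4\pi}{RL}\big(A_j+o(1)\big)-\int q_jb^r\,d\zeta,\label{I1}\\
I_j(\zeta-a_j)&=16\pi\eps^2\ell_j\Big(\ell_j-\sum_{i\sim j}\frac{\ell_i}{(\xi_i-\xi_j)^2}+o(1)\Big).\label{I2}
\end{align}
If these six numbers vanish, then $u$ solves (\ref{u}).
\end{proposition}

\begin{proof}
{\bf Step 1.} The Pohozaev identity. Let $\Phi=\partial u\cdot\partial u$ be the Hopf differential, and let $\mathbf n$ be the outer normal of $\Omega_j$. Since $X$ is conformal, integration by parts gives
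\begin{align}
\int_{\Omega_j}W\Delta u\cdot(X\cdot Du)={}&2\,\mathrm{Im}\oint_{\partial\Omega_j}XW\Phi\,d\zeta+\frac12\int_{\Omega_j}(X\cdot DW)|Du|^2\nonumber\\
&+\frac12\int_{\Omega_j}\mathrm{div}\Big(\frac{k^2W}{r^2}X\Big)|u'|^2-\frac12\int_{\partial\Omega_j}\frac{k^2W}{r^2}|u'|^2X\cdot\mathbf n .\label{pohid}
\end{align}
Here the first term on the right is a complex line integral. By (\ref{w0}) and Proposition \ref{dir}, on $\partial\Omega_j$ we have $W\Phi=\Phi_0+o(\eps^2\delta^{-2})$, where
$$
\Phi_0=4\,\partial w_0\,\overline{\bar\partial w_0}=-\sum_{i=1,3}\frac{4\lambda_i\lambda_2}{(\zeta-a_i)^2(\zeta-a_2)^2}.
$$
So this term equals $4\pi\,\mathrm{Res}_{a_j}(X\Phi_0)$, up to $o(\eps^2/\delta)$ if $X=1$, and up to $o(\eps^2)$ if $X=\zeta-a_j$. By (\ref{in}) we also have
\begin{equation}\label{log}
\int_{\Omega_j}|u'|^2d\zeta=\int_{\Omega_j}|\omega_j'|^2d\zeta+O(\lambda^2)=8\pi\lambda_j^2\big(L+O(1)\big).
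\end{equation}

{\bf Step 2.} The case $X=1$. By (\ref{scales}), the residue term is
$$
32\pi\sum_{i\sim j}\frac{\lambda_i\lambda_j}{(a_j-a_i)^3}=\frac{4\pi}{RL}A_j .
$$
The second term of (\ref{pohid}) is $4\pi/R+O(\eps)$ by (\ref{Sb}). The third is $O(\eps^2)$ by (\ref{log}). The fourth is $O(\kappa^2\eps^2\delta)=o(\eps^2/\delta)$. Finally, $(b\cdot\nabla u)\cdot\partial_ru=(Sb)^r$, and (\ref{Sb}) gives (\ref{I1}).

{\bf Step 3.} The case $X=\zeta-a_j$. The residue term is $-16\pi\sum_{i\sim j}\lambda_i\lambda_j(a_j-a_i)^{-2}$. The third term of (\ref{pohid}) is
$$
8\pi\kappa^2\lambda_j^2(L+O(1))=16\pi\eps^2\ell_j^2+o(\eps^2).
$$
The fourth is $O(\eps^2/L)$. The second term and the drift term are $\lesssim\int_{\Omega_j}s|\nabla u|^2d\zeta\lesssim\lambda$, and $\lambda\lesssim\eps^3$. This proves (\ref{I2}).

{\bf Step 4.} The multipliers. The field $\Delta u+|\nabla u|^2u-b\cdot\nabla u$ is orthogonal to $u$. By (\ref{proj}), it therefore equals $\sum c_{ji}Z_{ji}+O(|\phi|\,|\sum c_{ji}Z_{ji}|)$. By (\ref{in}), the pair $(\lambda_jI_j(1),I_j(\zeta-a_j))$ is the image of $(c_{j1},c_{j2})$ under a matrix which converges to the invertible Gram matrix $(\int\chi\,\Xi_i\cdot\Xi_{i'}dy)$. If all six numbers vanish, then all $c_{ji}$ vanish, and (\ref{u}) holds.
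\end{proof}

\section{Existence of self-similar solutions}

\subsection{Estimates for the self-similar Stokes operator}

Let $\mathbb P$ be the Leray projection, and let $O_\sigma$ be the kernel of $e^{\nu\sigma\Delta}\mathbb P$ in $\R^3$. We use Oseen's classical bounds (see \cite[Chapter 11]{LR})
\begin{equation}\label{oseen}
|\nabla^mO_\sigma(x)|\le C(|x|^2+\sigma)^{-(3+m)/2},\qquad m=0,1,2.
\end{equation}
With $\tau=\sqrt{1+\sigma}$, define for a vector field $f$ and a tensor field $\Theta$
\begin{align*}
\cG f(x)&=\int_0^\infty\!\!\int O_\sigma(x-\tau y)f(y)\,dy\,d\sigma,\\
\cG\nabla\cdot\Theta(x)&=\int_0^\infty\!\!\int\nabla O_\sigma(x-y):\tau^{-2}\Theta(y/\tau)\,dy\,d\sigma .
\end{align*}
The two definitions agree for compactly supported $\Theta\in W^{1,2}$. The first is Duhamel's formula at $t=-1$ for the Stokes system on $(-\infty,0)$ with force $(-t)^{-3/2}f(x/\sqrt{-t})$. Hence $V=\cG f$ is divergence free and solves $-\nu\Delta V+\frac12(V+x\cdot\nabla V)+\nabla P=f$. The operator $\cG$ preserves symmetry.

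\begin{lemma}\label{stress}
Let $\|\Theta\|_\sharp=\sup_x(R+|x|)^2\|\Theta\|_{L^4(B_1(x))}$. Then
$$
|\cG\nabla\cdot\Theta(x)|\le\frac{C\|\Theta\|_\sharp}{R\,(R+|x|)},\qquad[\cG\nabla\cdot\Theta]_{C^{1/8}(\R^3)}\le C\|\Theta\|_\sharp .
$$
\end{lemma}

\begin{proof}
Let $\|\Theta\|_\sharp=1$ and $\Theta_\sigma=\tau^{-2}\Theta(\cdot/\tau)$. Then $\|\Theta_\sigma\|_{L^4(B_\tau(y))}\le\tau^{3/4}(R\tau+|y|)^{-2}$ for all $y$. We use H\"older's inequality on $B_\tau(x)$, and cover the complement by balls of radius $\tau$. This gives
\begin{align*}
\int\frac{|\Theta_\sigma(y)|\,dy}{(|x-y|^2+\sigma)^2}&\le\frac{C\sigma^{-7/8}\tau^{3/4}}{(R\tau+|x|)^2}+C\int_{|x-y|>\tau}\frac{dy}{|x-y|^4(R\tau+|y|)^2}\\
&\le\frac{C\sigma^{-7/8}\tau^{3/4}}{(R\tau+|x|)^2}.
\end{align*}
The integral of the last expression over $\sigma\le1$ is at most $C(R+|x|)^{-2}$. The integral over $\sigma\ge1$ is at most
$$
C\int_1^\infty\frac{d\sigma}{\sqrt\sigma\,(R\sqrt\sigma+|x|)^2}\le\frac C{R(R+|x|)}.
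$$
By (\ref{oseen}), a H\"older quotient of order $1/8$ costs a factor $\sigma^{-1/16}$, and the integral still converges.
\end{proof}

We denote the planar Stokeslet by
$$
\Gamma(y)=\frac1{4\pi\nu}\Big(-\log|y|\,I+\frac{y\otimes y}{|y|^2}\Big).
$$

\begin{lemma}\label{ring}
Let $f$ be symmetric and supported in $\{|\zeta|\le1\}$.

{\rm(i)} At a point $x$ with coordinate $\zeta$,
$$
|\cG f(x)|\le\frac{CR}{R+|x|}\int\Big(1+\log^+\frac1{|\zeta-\zeta'|}\Big)|f(\zeta')|\,d\zeta'.
$$

{\rm(ii)} If $f$ is meridional, then $(\cG f)^\parallel(\zeta)=\int\mathsf G(\zeta,\zeta')f(\zeta')\,d\zeta'$. For $|\zeta|,|\zeta'|\le C\delta$, the kernel satisfies
$$
\mathsf G(\zeta,\zeta')=\Gamma(\zeta-\zeta')+C_R+O(R\delta^{1/2}),
$$
where $C_R$ is a diagonal matrix, independent of $\zeta$ and $\zeta'$, with $|C_R|\le C\log R$.
\end{lemma}

\begin{proof}
(i) Let $\mathcal C$ be the circle with coordinate $\zeta'$, and let $A$ be its distance from the origin, which is comparable to $R$. Let $d=|\zeta-\zeta'|$ and $t=\tau-1$. The distance from $x$ to $\tau\mathcal C$ is at least $|d-At|$. By (\ref{oseen}),
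\begin{equation}\label{circ}
\int_{\mathcal C}|O_\sigma(x-\tau y)|\,d\mathcal H^1(y)\le\frac C{\tau\,((d-At)^2+\sigma)} .
\end{equation}
The integral of this over $\sigma$ is at most
$$
C\int_0^\infty\frac{dt}{(d-At)^2+t+t^2}.
$$
The ranges $t\le d/(2A)$ and $t\ge2d/A$ contribute at most $C\log(1+2/(Ad))$. The remaining range contributes at most $C\min\{1,1/d\}$. Since $(1+d)^{-1}\le CR/(R+|x|)$, (i) follows.

(ii) We have $\mathsf G=\int_0^\infty g_\sigma\,d\sigma$, where $g_\sigma(\zeta,\zeta')$ is the meridional block of
$$
\int_{-\pi r'}^{\pi r'}O_\sigma\big(x-\tau y(t)\big)\mathsf R_{t/r'}\,dt,\qquad y(t)=\mathsf R_{t/r'}(r',0,z'),\quad x=(r,0,z).
$$
As in (\ref{circ}), for all $\sigma>0$,
\begin{equation}\label{gs}
|g_\sigma|\le C\tau^{-1}\sigma^{-1},\qquad|D_{\zeta,\zeta'}g_\sigma|\le C\sigma^{-3/2}.
\end{equation}

Now let $\sigma\le R^{-2}$. Replacing $\tau$ by $1$ changes $g_\sigma$ by at most $CR\sigma\int(t^2+\sigma)^{-2}dt\le CR\sigma^{-1/2}$. Next, for $|t|\le R$, we replace $y(t)$ by $(r',t,z')$ and $\mathsf R_{t/r'}$ by $I$. This costs at most
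$$
\frac CR\int\Big(\frac{t^2}{(t^2+\sigma)^2}+\frac{|t|}{(t^2+\sigma)^{3/2}}\Big)dt\le\frac C{R\sqrt\sigma}.
$$
The range $|t|\ge R$ contributes $O(R^{-2})$, both on the circle and on the line. The integral of the meridional block of $O_\sigma$ along the line is the planar Oseen kernel $-\partial_\sigma e^{\nu\sigma\Delta}\Gamma$. Hence
\begin{equation}\label{line}
g_\sigma(\zeta,\zeta')=-\partial_\sigma\big(e^{\nu\sigma\Delta}\Gamma\big)(\zeta-\zeta')+O(R\sigma^{-1/2})\qquad\text{for }\sigma\le R^{-2}.
\end{equation}

We use (\ref{line}) for $\sigma\le\delta$, and the second bound in (\ref{gs}) for $\sigma\ge\delta$. Since $|De^{\nu\delta\Delta}\Gamma|\le C\delta^{-1/2}$, we obtain the expansion with
$$
C_R=\int_\delta^\infty g_\sigma(0,0)\,d\sigma-\big(e^{\nu\delta\Delta}\Gamma\big)(0).
$$
This matrix is diagonal by the reflection $z\mapsto-z$. By (\ref{line}), replacing $\delta$ by $R^{-2}$ in this formula changes it by $O(1)$. Then the first bound in (\ref{gs}) gives $|C_R|\le C\log R$.
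\end{proof}

\subsection{The velocity and the drags}

Let $(\pp,V)\in\mathcal P\times\mathcal V$, and let $u$ be given by Proposition \ref{dir}. We split off the main part of the elastic force, and set
\begin{gather}
E=\chi Sb+T\nabla\chi-\sum_jq_jb^\parallel,\label{E}\\
V_0=-\Lambda\cG E-\cG\nabla\cdot\big(V\otimes V+\Lambda(1-\chi)T\big),\label{V0}
\end{gather}
where $\chi=\chi(\zeta)$. By (\ref{out}) and (\ref{Sb}), $\int|E|\,d\zeta\lesssim\eps$. Also $|E|\lesssim\lambda^{-2}$. We apply Lemma \ref{ring}(i), and split the integral at $|\zeta-\zeta'|=\eps^5$. This gives $|\cG E|\lesssim\eps/(R+|x|)$.

By (\ref{VV}) and (\ref{out}), the tensor in (\ref{V0}) has $\sharp$-norm at most $CL^{1/4}$. Since $R$ is comparable to $L^{1/2}$, Lemma \ref{stress} gives, for large $k$,
\begin{equation}\label{V0b}
|V_0|\le\frac1{R+|x|},\qquad\Big(\frac x2+V_0\Big)^\parallel=\beta e_r+O(\eps^{1/5})\quad\text{on the cores}.
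\end{equation}
Here $e_r=(1,0)$, and $\beta=R/2+O(1/R)$ is the same for the three cores. We used that $V_0^z$ vanishes at $\zeta=0$ by symmetry.

The force $q_jb^\parallel$ on the cores is not small, and it depends on the velocity. So we solve for it implicitly. Let $\mu=q\,dy$. Let $\mathcal X$ be the space of $B\in L^2(\mu;\R^2)$ with $B^r$ even and $B^z$ odd under $y\mapsto\bar y$. For $B\in\mathcal X$, the vector $\int B\,d\mu$ is parallel to $e_r$.

\begin{proposition}\label{drag}
For large $k$, there are unique $b_1,b_2,b_3\in\mathcal X$ such that the field
$$
V^\sharp=V_0-\Lambda\cG f,\qquad f=\sum_jq_j\,b_j(y_j),
$$
satisfies $(x/2+V^\sharp)^\parallel=b_j(y_j)$ on the $j$-th core. Moreover $V^\sharp\in\mathcal V$, and the drags $F_j=\int b_j^r\,d\mu$ satisfy
\begin{equation}\label{F}
\bar F=\frac{4\pi}R\big(\varsigma^2+o(1)\big),\qquad F_j-\bar F=-\frac{4\pi}{RL}\big(\varsigma^2(d_j-\bar d)+o(1)\big).
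\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} The equation on the cores. Let $\mathcal KB=\Gamma*(B\mu)$. Its Hilbert-Schmidt norm on $\mathcal X$ is bounded uniformly in $k$. On a single core we use
$$
\Gamma(\lambda_jy)=\Gamma(y)+\frac1{4\pi\nu}\log\frac1{\lambda_j}\,I .
$$
Between different cores we have $\Gamma(\zeta-\zeta')=\Gamma(a_j-a_i)+O(\eps^{1/2})$. By Lemma \ref{ring}(ii) and (\ref{V0b}), the condition on the $b_j$ reads
\begin{equation}\label{core}
b_j+\Lambda\mathcal Kb_j+\frac\Lambda{4\pi\nu}\sum_iM_{ji}F_i\,e_r+\mathcal E_j(b_1,b_2,b_3)=\beta e_r+O(\eps^{1/5}).
\end{equation}
Here $\mathcal E$ is a linear operator on $\mathcal X^3$ of norm $O(\eps^{1/3})$, and the right side does not depend on the $b_j$. The matrix is
$$
M_{jj}=L+L'-\log\ell_j,\qquad M_{ji}=L'+1-\log|\xi_i-\xi_j|\quad(i\ne j),
$$
with $L'=\log(1/\delta)+4\pi\nu(C_R)_{rr}=2L+O(\log L)$.

{\bf Step 2.} Inversion. Let $\mathsf P_0$ be the orthogonal projection of $\mathcal X$ onto the fields with zero mean. For such a field $B$,
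$$
\int B\cdot\mathcal KB\,d\mu=\frac c\nu\int_{\R^2}|\xi|^{-2}\big|\widehat{\mathbb P(B\mu)}\big|^2d\xi\ge0 .
$$
Hence $I+\Lambda\mathsf P_0\mathcal K$ is invertible on these fields, and the inverse has norm at most one. So there is $B^*\in\mathcal X$ with
$$
\int B^*d\mu=e_r,\qquad B^*+\Lambda\mathcal KB^*=c_1e_r,\qquad\|B^*\|+|c_1|\le C .
$$
We stress that $B^*$ and $c_1$ do not depend on $j$.

Consider (\ref{core}) with $\mathcal E=0$ and a general right side $(g_j)$. Applying $\mathsf P_0$ gives
$$
b_j=F_jB^*+(I+\Lambda\mathsf P_0\mathcal K)^{-1}\mathsf P_0g_j .
$$
Taking the mean then gives a linear system for $F=(F_1,F_2,F_3)$. Its matrix is $\frac\Lambda{4\pi\nu}M+c_1I$, and its right side is the mean of $g_j^r$ up to $O(\|\mathsf P_0g_j\|)$. We can write
$$
M+\frac{4\pi\nu c_1}\Lambda I=LI+L'\,\mathbf 1\otimes\mathbf 1+M',\qquad\mathbf 1=(1,1,1),
$$
where $|M'|\le C$. The $j$-th row sum of $M'$ is $d_j$ plus a constant independent of $j$. The inverse of this matrix has norm $O(1/L)$. Thus the operator with $\mathcal E=0$ has a uniformly bounded inverse, and (\ref{core}) is uniquely solvable by a Neumann series.

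{\bf Step 3.} The drags. Step 2 gives $\|b_j\|\le CR$, so $\mathcal E$ can be absorbed in the error on the right of (\ref{core}). Therefore $b_j=F_jB^*+O(\eps^{1/5})$ and
\begin{equation}\label{Fsys}
LF_j+3L'\bar F+(M'F)_j=\frac{4\pi\nu}\Lambda\beta+O(\eps^{1/5}).
\end{equation}
In particular $|F|\le CR/L\le C/R$, and $\|b_j\|\le C/R$. Averaging (\ref{Fsys}) over $j$ gives
$$
\bar F=\frac{2\pi\nu R}{7\Lambda L}(1+o(1))=\frac{4\pi}R(\varsigma^2+o(1)).
$$
Subtracting the average from (\ref{Fsys}) gives first $F_j-\bar F=O(1/(RL))$, and then
$$
L(F_j-\bar F)=-\bar F(d_j-\bar d)+O\Big(\frac1{RL}\Big).
$$
This proves (\ref{F}).

{\bf Step 4.} The bounds on $V^\sharp$. By the Cauchy-Schwarz inequality and $\|b_j\|\le C/R$,
$$
\int|f|\,d\zeta\le\frac CR,\qquad\sup_\zeta\int|f(\zeta')|\log^+\frac1{|\zeta-\zeta'|}\,d\zeta'\le\frac{CL}R .
$$
Lemma \ref{ring}(i) and Minkowski's inequality give
$$
(R+|x|)|\cG f(x)|\le CL,\qquad(R+|x|)\|\cG f\|_{L^8(B_1(x))}\le C .
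$$
By (\ref{oseen}), $\cG$ maps $L^2$ fields supported in $\{|\zeta|\le1\}$ boundedly into $C^{1/4}$, for each fixed $k$. Together with (\ref{V0b}), this shows that $V^\sharp\in\mathcal V$ for large $k$.
\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf Step 1.} The fixed point. For $(\pp,V)\in\mathcal P\times\mathcal V$, let
$$
Y_j=I_j(1)+\int q_jb^r\,d\zeta-F_j,
$$
and define
$$
\cR(\pp,V)=\Big(\frac R{4\pi}\bar Y,\ \Big(\frac{RL}{4\pi}(Y_j-\bar Y)\Big)_{j=1,3},\ \Big(\frac{I_j(\zeta-a_j)}{16\pi\eps^2\ell_j}\Big)_{j=1,2,3}\Big).
$$
By Propositions \ref{poh} and \ref{drag}, and since $\bar A=0$,
\begin{equation}\label{conv}
\cR(\pp,V)=\cR_\infty(\pp)+o(1)\qquad\text{uniformly on }\mathcal P\times\mathcal V .
\end{equation}
By the choice of $\mathcal P$, for large $k$ the map
$$
(\pp,V)\mapsto\big(\pp-\cR_\infty'(\pp_*)^{-1}\cR(\pp,V),\ V^\sharp\big)
$$
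sends $\mathcal P\times\mathcal V$ into itself.

Fix such a $k$. The map is continuous for the topology of locally uniform convergence. This follows from Proposition \ref{dir}, from dominated convergence in the integrals defining $\cG$, and from the unique solvability of (\ref{core}) with uniform bounds. The fields $V^\sharp$ are bounded in $C^{1/8}$, so the image is relatively compact. The Schauder-Tychonoff theorem gives a fixed point $(\pp,V)$.

{\bf Step 2.} The equations. At the fixed point $V=V^\sharp$. Hence $b_j(y_j)=b^\parallel$ on the $j$-th core, so that $F_j=\int q_jb^r\,d\zeta$ and $Y_j=I_j(1)$. Since $\cR(\pp,V)=0$, all six numbers in Proposition \ref{poh} vanish. Thus $u$ solves (\ref{u}), and $\nabla\cdot T=Sb$.

By (\ref{E}), $f+E=\nabla\cdot(\chi T)$. Then (\ref{V0}) gives
$$
V=-\cG\nabla\cdot(V\otimes V+\Lambda T).
$$
So $V$ is divergence free and solves (\ref{V}) in the sense of distributions. The fields $V$ and $\nabla u$ are locally H\"older continuous. The interior Schauder estimates for the Laplacian and the steady Stokes system, applied alternately to (\ref{u}) and (\ref{V}), show that $u$, $V$ and $P$ are smooth. Hence (\ref{ss}) is a smooth solution of (\ref{EL}).

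{\bf Step 3.} Decay and nontriviality. The decay of $V$ and $\nabla u$ is contained in (\ref{VV}) and (\ref{out}). By (\ref{in}), $u$ is not constant. Finally, $\int q_jb^r\,d\zeta=F_j=O(1/R)$ and $\int q_j\,d\zeta=4\pi+o(1)$. Since $b=x/2+V$, the $q_j$-weighted mean of $V^r$ is $-R/2+o(1)$. So $V\not\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By (\ref{conv}), the parameters of the fixed points converge to $\pp_*$, the only zero of $\cR_\infty$ in $\mathcal P$. So $\varsigma\to1$. Since $L=(\frac12+o(1))\log k$, the radius $R_k=R$ has the stated asymptotics.

By (\ref{in}), Lemma \ref{approx} and Proposition \ref{dir}, $\|\nabla u_k\|_{L^\infty}$ is comparable to $1/\lambda=k^{3/2+o(1)}$. The lower bound for $V_k$ was obtained in Step 3 above. By (\ref{Sb}) and (\ref{log}), each disc $\Omega_j$ carries the energy $8\pi+o(1)$. By (\ref{out}), the rest of $\{|\zeta|\le1\}$ carries the energy $o(1)$. Since the three discs shrink to $\zeta=0$, the proof is complete.
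\end{proof}

\end{document}
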